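# The sharp-interface limit of quasi-incompressible and Korteweg two-phase flows with unmatched densities and viscosities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Navier–Stokes/Cahn–Hilliard systems with a mass-averaged velocity, including the Lowengrub–Truskinovsky model, on the two- or three-dimensional torus. We prove that, as the interface width $\varepsilon$ tends to zero, weak solutions with well-prepared data converge to the two-phase incompressible Navier–Stokes flow with surface tension, for as long as that flow is smooth. The contrasts in density and viscosity may be arbitrarily large, and logarithmic potentials are allowed. Unless the area of the limiting interface is constant, convergence in relative energy holds if and only if the mobility satisfies $m\gg\varepsilon^3$. No upper bound on $m$ is needed, and the case $m=\infty$ gives the sharp-interface limit of the Navier–Stokes–Korteweg system. The error estimate is optimal up to a logarithm. The proof combines a relative Bresch–Desjardins estimate with a solenoidal Lipschitz corrector for the viscosity jump.

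## 1. Introduction

A diffuse-interface model replaces the boundary between two fluids by a layer of width $\varepsilon$. Its use rests on the expectation that the classical free boundary problem is recovered as $\varepsilon\to0$. For fluids of different densities, Lowengrub and Truskinovsky [21] proposed a model based on the mass-averaged velocity and supported this expectation by formal asymptotics. We give a proof.

### 1.1. Model description

Let $d\in\{2,3\}$, $Q_T=\mathbb T^d\times(0,T)$, $0<\varepsilon\le1$ and $0<m\le\infty$. The phase field $\phi$ takes values in a compact interval $I$ and determines the density $\rho=\varrho(\phi)$. We study

$$
\begin{aligned}
&\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\rho\nabla\frac{\mu}{\varrho'(\phi)}+\nabla q=\operatorname{div}S,\\
&\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \operatorname{div}u=m\Delta q,\\
&\mu=-\varepsilon\Delta\phi+\varepsilon^{-1}W'(\phi),\qquad S=S(\nabla u)=2\nu(\phi)\mathbb Du+\lambda(\phi)(\operatorname{div}u)\mathbb I .
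\end{aligned}\tag{1.1}
$$

Here $\mathbb Du$ is the symmetric gradient. If $m=\infty$, the equation for $\operatorname{div}u$ is dropped and all terms containing $q$ are zero. We usually omit the argument $\phi$. Put

$$
b=\frac{\varrho}{\varrho'},\qquad e=\frac\varepsilon2|\nabla\phi|^2+\frac W\varepsilon,\qquad \mathcal E=\int_{\mathbb T^d}\Big(\frac12\rho|u|^2+e\Big)dx .
$$

The capillary force satisfies

$$
\rho\nabla(\mu/\varrho')=\nabla(b\mu)-\mu\nabla\phi,\qquad \mu\nabla\phi=\operatorname{div}(e\mathbb I-\varepsilon\nabla\phi\otimes\nabla\phi).\tag{1.2}
$$

The Korteweg form (1.1) follows [14, 17]. It contains three models.

* **The volume-fraction model of [14].** After reversing the sign of $\phi$, its density is proportional to $1+\alpha\phi$, its force is $-\nabla p-\phi\nabla\mu$, and $\partial_t\phi+\operatorname{div}(\phi u)=m_0\Delta(\mu-\alpha p)$. Take $q=p-\mu/\alpha$ and $m=\alpha^2m_0$.
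* **The Lowengrub–Truskinovsky model.** Here $1/\rho=\mathrm{const}-\alpha c$, the free energy density is $\rho(\frac\varepsilon2|\nabla c|^2+\varepsilon^{-1}\Psi(c))$, and $\rho(\partial_tc+u\cdot\nabla c)=m_0\Delta\mu_{\rm LT}$. Take $d\phi=\sqrt\rho\,dc$, $W=\rho\Psi$, $q=-\mu_{\rm LT}/\alpha$ and $m=\alpha^2m_0$. The pressure is $b\mu-e+q$.
* **The Navier–Stokes–Korteweg system.** Take $m=\infty$. For $\varrho(\phi)=\phi$ the force is $\varepsilon\rho\nabla\Delta\rho-\varepsilon^{-1}\nabla(\rho W'-W)$. Other choices of $\varrho$ give density-dependent capillarity.

Adding an affine function of $\rho$ to $W$ does not change the evolution. We use this freedom to normalize $W$ to vanish at two wells $\phi_\pm$, and set

$$
\rho^\pm=\varrho(\phi_\pm),\qquad \nu^\pm=\nu(\phi_\pm),\qquad \sigma=\int_{\phi_-}^{\phi_+}\sqrt{2W(r)}\,dr .
$$

In the limit, a closed hypersurface $\Gamma(t)$ separates open sets $\Omega^\pm(t)$. Let $s$ be its signed distance, positive in $\Omega^+$, and let $n=\nabla s$ and $\chi=1_{\Omega^+}$. With $\Sigma^\pm=2\nu^\pm\mathbb Dv^\pm-p^\pm\mathbb I$, the limit problem is

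$$
\begin{aligned}
&\rho^\pm(\partial_tv^\pm+v^\pm\cdot\nabla v^\pm)=\operatorname{div}\Sigma^\pm,\qquad\operatorname{div}v^\pm=0&&\text{in }\Omega^\pm(t),\\
&v^+=v^-,\qquad\partial_ts+v^\pm\cdot n=0,\qquad(\Sigma^+-\Sigma^-)n=\sigma(\operatorname{div}n)n&&\text{on }\Gamma(t).
\end{aligned}\tag{1.3}
$$

We write $v=\chi v^++(1-\chi)v^-$. See [22] for the local theory of this problem.

### 1.2. State of the art

For mass-averaged models, Abels constructed weak solutions under a spatial regularization [1] and local strong solutions [2]. The limit of equal densities was studied in [13]. Fei, Fei, Liu and Wu [14] obtained global weak solutions without regularization, for strongly singular potentials and $S=\rho\,\mathbb Du$. To our knowledge, sharp-interface limits of these models have only been derived formally [9, 21].

For the Navier–Stokes–Korteweg system, formal expansions are given in [12]. Abels, Daube, Kraus and Kröner [3] proved convergence under the additional assumption that the energies converge.

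More is known when the velocity is solenoidal. Abels and Lengeler [8] obtained varifold limits for the volume-averaged model of [7], and non-convergence in a radial setting when the mobility decays faster than $\varepsilon^3$. For Navier–Stokes/Allen–Cahn systems with equal densities, convergence to (1.3) was proved in [5] in two dimensions, and in [6] in two and three dimensions with equal viscosities. Further results on those systems are in [4, 18, 20].

### 1.3. Main results

**Assumption 1.1.** The functions $\varrho,\nu,\lambda$ are smooth on $I$, with $\varrho,\varrho',\nu>0$ and $2\nu+d\lambda\ge0$. The potential $W:I\to[0,\infty]$ is continuous, and smooth on the interior $I^\circ$. It has exactly two zeros $\phi_-<\phi_+$. They lie in $I^\circ$ and satisfy $W''(\phi_\pm)>0$. Both $W''$ and $(W'/\varrho')'$ are bounded below.

This includes double wells of Flory–Huggins type and with power singularities.

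**Definition 1.2.** A pair $(u,\phi)$, with $q=m^{-1}\Delta^{-1}\operatorname{div}u$, is a *weak solution* with data $(u_0,\phi_0)$ if the following hold. The times $t$ and $t_0<t_1$ range over a set $\mathcal T\subset[0,T]$ of full measure containing $0$, and $(u,\phi)(0)=(u_0,\phi_0)$. Double integrals are over $(t_0,t_1)\times\mathbb T^d$.

1. We have $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$, $\phi\in C_tL^2_x\cap L^\infty_tH^1_x\cap L^2_tH^2_x$ and $\partial_t\phi\in L^1(Q_T)$. Almost everywhere, $\phi\in I$ and
$$\partial_t\phi+u\cdot\nabla\phi=-b\operatorname{div}u.\tag{1.4}$$

2. The identity
$$\Big[\int\rho u\cdot\varphi\Big]_{t_0}^{t_1}=\iint\Big(\rho u\cdot(\partial_t\varphi+u\cdot\nabla\varphi)-S:\nabla\varphi-\nabla q\cdot\varphi+\mathcal K(\varphi)\Big)\tag{1.5}$$
holds in two cases:
   * (a) $\varphi$ is smooth and solenoidal, and $\mathcal K(\varphi)=\varepsilon\nabla\phi\otimes\nabla\phi:\nabla\varphi$;
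   * (b) $\varphi=\beta(\phi)A$ with $\beta\in C_c^\infty(I^\circ)$ and $A$ smooth, and $\mathcal K(\varphi)=(\mu/\varrho')\operatorname{div}(\rho\varphi)$.

3. The energy inequality holds:
$$\mathcal D(t):=\mathcal E(0)-\mathcal E(t)-\int_0^t\!\!\int\big(S:\nabla u+m|\nabla q|^2\big)\ge0.\tag{1.6}$$

4. The Bresch–Desjardins (BD) inequality holds:
$$\mathcal B:=\iint\Big(\frac{\varepsilon|\Delta\phi|^2}{\varrho'}+\frac1\varepsilon\Big(\frac{W'}{\varrho'}\Big)'|\nabla\phi|^2+S:\nabla\frac{\nabla\phi}\rho+\nabla q\cdot\frac{\nabla\phi}\rho\Big)\le\frac{K\mathcal E(0)}\varepsilon.\tag{1.7}$$
The second integrand is zero where $\phi\in\partial I$. The constant $K=K(I,\varrho,\nu,\lambda)$ is fixed and sufficiently large.

Proposition A.1 provides global weak solutions for all finite-energy data such that $\phi_0$ is not identically an endpoint of $I$.

Fix a solution of (1.3) on $[0,T]$ for which $\Gamma$ is smooth and $v^\pm,p^\pm$ are smooth up to $\Gamma$. Choose $s_0\le1/4$ such that $s$ is smooth on $\{|s|\le2s_0\}$. Let $\eta\in C_c^\infty((-s_0,s_0);[0,1])$ be such that $1-\eta(r)$ is comparable to $r^2$ on $[-s_0,s_0]$. Let $\vartheta$ be smooth, odd and nondecreasing, equal to the identity near $0$ and constant on $[s_0,\infty)$. Define

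$$
\xi=\eta(s)n,\qquad f=\sqrt{2W}\,1_{[\phi_-,\phi_+]},\qquad\theta=\frac1\sigma\int_{\phi_-}^{\phi}f(r)\,dr\in[0,1].
$$

Following [15, 16, 18], we use the relative energy

$$
E=\int\frac\rho2|u-v|^2+E_{\rm int}+E_{\rm vol},\qquad E_{\rm int}=\int(e-\sigma\xi\cdot\nabla\theta),\qquad E_{\rm vol}=\int(\chi-\theta)\vartheta(s).
$$

**Theorem 1.3 (Sharp-interface limit).** *Let Assumption 1.1 hold. There are $c,C>0$, independent of $\varepsilon$ and $m$, with the following property. Set*

$$\gamma^2=\varepsilon+\frac{\varepsilon^3}m,\qquad\Lambda^2=E(0)+\gamma^2|\ln\gamma|^2 .$$

*Every weak solution with $E(0)+\gamma\le c$ satisfies*

$$
\sup_{t\in\mathcal T}\big(E(t)+\mathcal D(t)\big)+\int_{Q_T}\big(|\operatorname{div}u|^2+m|\nabla q|^2\big)\le C\Lambda^2,\tag{1.8}
$$

$$
\|u-v\|_{L^\infty_tL^2_x}+\|\rho-\rho^+\chi-\rho^-(1-\chi)\|_{L^\infty_tL^1_x}+\|\nabla(u-v)\|^2_{L^2(Q_T)}\le C\Lambda.\tag{1.9}
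$$

**Theorem 1.4 (Optimality).** *Suppose in addition that the area $|\Gamma(t)|$ is not constant. Consider a sequence of weak solutions with $\varepsilon\to0$, arbitrary $m=m_\varepsilon\in(0,\infty]$, and $E(0)\to0$. Then $E(t)\to0$ for almost every $t$ if and only if $m_\varepsilon/\varepsilon^3\to\infty$. In that case there is $c>0$ such that, for small $\varepsilon$,*

$$\int_{Q_T}\big(|\operatorname{div}u|^2+m|\nabla q|^2\big)\ge c\gamma^2 .$$

**Remark 1.5 (Initial data).** Let $Q'=f(Q)$ with $Q(0)\in(\phi_-,\phi_+)$. Since $Q$ approaches the wells exponentially, the data $u_0=v(0)$, $\phi_0=Q(\vartheta(s)/\varepsilon)$ satisfy $E(0)\le C\varepsilon^2$. For these data the right side of (1.9) is $O(\sqrt\varepsilon\,|\ln\varepsilon|)$, uniformly in $m\in[\varepsilon^2,\infty]$.

**Remark 1.6 (The mobility).** For the volume-averaged model, constant mobility leads to a Navier–Stokes/Mullins–Sekerka system [7, 8]. For mass-averaged models it leads to the classical problem. The reason is that a mass flux across the interface forces a jump of $u$, which viscosity excludes.

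**Remark 1.7 (The solution class).** Classical solutions with values in $I^\circ$ are weak solutions; see (A.2) with $\delta=0$. The constraint $\phi\in I$ is part of the model, so vacuum is excluded also when $m=\infty$. Definition 1.2 differs from the one in [14] in the form of the BD inequality and in not requiring $W'(\phi)\in L^1(Q_T)$. We neither prove nor need that integrability.

### 1.4. Strategy of proofs

There are two obstacles to a Gronwall estimate for $E$.

First, the flow stretches the interface. This produces a term that is linear in the defect

$$N=\varepsilon\nabla\phi-f(\phi)\xi,$$

whereas $E$ controls $N$ only quadratically. Abels, Fischer and Moser [6] treated this term with the Allen–Cahn dissipation. In (1.1) no norm of $\mu$ is dissipated. We recover the term from the momentum equation instead, by testing with a compressible field concentrated in the layer. The error is cubic in $N$. We control it by a relative version of the BD estimate of [10, 14] and a cancellation at the wells.

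Second, $\nabla v$ jumps when $\nu^+\ne\nu^-$. Fischer and Hensel [15] handled this for sharp interfaces by correcting $v$ with a field built from a mollified height function. We use their idea with a different, explicit corrector. It is solenoidal and uniformly Lipschitz, so the exponent in (1.8) does not deteriorate with time.

### 1.5. Plan of the paper

Section 2 collects elementary bounds. Section 3 treats the stretching term, and Section 4 constructs the corrector. Sections 5 and 6 prove the two theorems. Appendix A constructs weak solutions.

## 2. Preliminaries

### 2.1. Notation

We write $\|\cdot\|$ for the norm of $L^2(\mathbb T^d)$, $(\nabla v)_{ij}=\partial_jv_i$, and $L=|\ln\gamma|$. The symbol $\langle g\rangle_B$ denotes the mean of $g$ over $B$. Constants in $\lesssim$ and $O(\cdot)$ depend only on the functions in Assumption 1.1, on $K$ and $T$, and on the fixed limit solution and cutoffs. In Sections 2–5 we assume that $E(0)\le1$ and that $\gamma$ is small.

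Extend $v^\pm,p^\pm$ smoothly to $\overline{Q_T}$. Since $v$ is continuous and solenoidal,

$$\nabla v^+-\nabla v^-=\mathbf j\otimes n\quad\text{on }\Gamma,\qquad\mathbf j\cdot n=0,\tag{2.1}$$

for a smooth field $\mathbf j$. Put $H=\operatorname{div}\xi$ and $a=\xi\cdot(\nabla v^+)\xi$. The field $\xi$ is a gradient, and $H=\operatorname{div}n$ on $\Gamma$.

The function $\partial_ts+v\cdot n$ vanishes on $\Gamma$, and by (2.1) its normal derivative there equals $a$ from both sides. Since $\partial_t\xi+\nabla(v\cdot\xi)=\nabla\big(\eta(s)(\partial_ts+v\cdot n)\big)$, we obtain

$$
|\partial_t\xi+\nabla(v\cdot\xi)-a\xi|\lesssim|s|,\qquad\big|(\partial_t+v\cdot\nabla)|\xi|^2\big|\lesssim s^2,\qquad|(\partial_t+v\cdot\nabla)\vartheta(s)|\lesssim|\vartheta(s)|.\tag{2.2}
$$

### 2.2. A priori estimates

Let $W_o=W-f^2/2$ be the part of $W$ outside $[\phi_-,\phi_+]$. The integrand of $E_{\rm int}$ is

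$$
\tilde e=\frac{|N|^2+(1-|\xi|^2)f^2}{2\varepsilon}+\frac{W_o}\varepsilon .\tag{2.3}
$$

In particular $s^2f^2/\varepsilon\lesssim\tilde e$.

Integration by parts gives $\|\mathbb Dz-d^{-1}(\operatorname{div}z)\mathbb I\|^2\ge\frac12\|\nabla z\|^2$, so $\int S(\nabla z):\nabla z\gtrsim\|\nabla z\|^2$. Also $\int e=E_{\rm int}-\sigma\int H\theta$. Hence $\mathcal E(0)\lesssim1$, and

$$
\sup_{\mathcal T}\mathcal E+\int_{Q_T}\big(|\nabla u|^2+m|\nabla q|^2\big)\lesssim1,\qquad\|\sqrt W\|^2\lesssim\varepsilon.\tag{2.4}
$$

The wells are nondegenerate. Thus, for every fixed Lipschitz function $g$ on $I$,

$$
|g(\phi)-g(\phi_+)\theta-g(\phi_-)(1-\theta)|\lesssim\sqrt W,\qquad\theta(1-\theta)\lesssim W.\tag{2.5}
$$

Integrating $f=(1-|\xi|^2)f+\varepsilon\xi\cdot\nabla\phi-\xi\cdot N$ and using (2.3), we find

$$
\int\big(\sqrt W+\varepsilon|\nabla\phi|\big)\lesssim\varepsilon+\sqrt{\varepsilon E_{\rm int}}.\tag{2.6}
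$$

Finally, take $\varphi=\beta(\phi)A/\rho$ in (1.5). The endpoint and inertial terms are controlled by (1.4) and (2.4), so

$$
\Big|\iint\Big(-\frac\mu{\varrho'}\operatorname{div}(\beta A)+S:\nabla\frac{\beta A}\rho+\nabla q\cdot\frac{\beta A}\rho\Big)\Big|\lesssim\|\beta\|_{W^{1,\infty}}\|A\|_{C^1(\overline{Q_T})}.\tag{2.7}
$$

By mollification, (2.7) also holds for $\beta=f$, because $\nabla\phi=0$ almost everywhere on $\{\phi=\phi_\pm\}$.

## 3. The stretching term

### 3.1. Relative BD estimate

Put $Y=\varepsilon^{-1}\|N\|^2+\varepsilon\|\nabla N\|^2$.

**Lemma 3.1.** *For almost every time, $\varepsilon\int|N|^2|\nabla\phi|^2\lesssim Y$. Moreover,*

$$\int_{t_0}^{t_1}Y\,dt\lesssim\gamma^2+\int_{t_0}^{t_1}E_{\rm int}\,dt.$$

*Proof.* Since $\phi$ is bounded, integration by parts gives

$$\int|N|^4=\int|N|^2N\cdot(\varepsilon\nabla\phi-f\xi)\lesssim\int|N|^2(\varepsilon|\nabla N|+|N|).$$

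Hence $\int|N|^4\lesssim\varepsilon Y$. The first claim follows from $\varepsilon|\nabla\phi|\lesssim|N|+1$.

Let $\tilde\mu=-\varepsilon\Delta\phi+\varepsilon^{-1}ff'$. The function $ff'=W'1_{[\phi_-,\phi_+]}$ is Lipschitz, and $\mu\operatorname{div}(f\xi)=\tilde\mu\operatorname{div}(f\xi)$. The first two terms of (1.7) have spatial integral

$$-\int\frac{\tilde\mu}{\varrho'}\Delta\phi+\frac1\varepsilon\int_{\{\phi\notin[\phi_-,\phi_+]\}}\Big(\frac{W'}{\varrho'}\Big)'|\nabla\phi|^2 .$$

The last term is at least $-C\varepsilon^{-2}E_{\rm int}$, since $N=\varepsilon\nabla\phi$ on that set. Multiply (1.7) by $\varepsilon^2$ and subtract $\varepsilon$ times the integral in (2.7) with $\beta=f$, $A=\xi$. This gives

$$
\varepsilon\iint\Big(-\frac{\tilde\mu}{\varrho'}\operatorname{div}N+S:\nabla\frac N\rho+\nabla q\cdot\frac N\rho\Big)\le C\varepsilon+C\int_{t_0}^{t_1}E_{\rm int}.\tag{3.1}
$$

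Direct computation shows that

$$
\tilde\mu+\operatorname{div}N=\frac{f'}\varepsilon\big((1-|\xi|^2)f-\xi\cdot N\big)-fH,\qquad\partial_iN_j-\partial_jN_i=\frac{f'}\varepsilon(\xi_iN_j-\xi_jN_i).
$$

Both right sides have squared $L^2$ norm $O(E_{\rm int}/\varepsilon+\varepsilon)$. By the div–curl identity, the spatial integral of the first term of (3.1) is at least $cY-C(E_{\rm int}+\varepsilon^2)$. By the first claim, the other two are bounded by

$$C\sqrt Y\big(\sqrt\varepsilon\|\nabla u\|+\varepsilon^{3/2}\|\nabla q\|\big).$$

Young's inequality and (2.4) finish the proof. ∎

### 3.2. Cancellation at the wells

The point of the next lemma is that its constant does not depend on $\gamma$.

**Lemma 3.2.** *Let $\psi=\phi-\phi_+$ or $\psi=\phi-\phi_-$, and let $A$ be a fixed smooth vector field. Then, for almost every time,*

$$\Big|\int\frac{\psi}{\psi^2+\gamma^2}\,|N|^2A\cdot\nabla\psi\Big|\lesssim Y.$$

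*Proof.* Note that $|\varepsilon\nabla\psi-N|\le f\lesssim|\psi|$. Let $\mathcal L=\ln\big(1+|N|^2/(\psi^2+\gamma^2)\big)$. Then

$$\frac{\psi\nabla\psi}{\psi^2+\gamma^2}=-\frac12\nabla\mathcal L+\frac{\psi\nabla\psi+|N|\nabla|N|}{\psi^2+\gamma^2+|N|^2}.$$

Since $\varepsilon|\psi||\nabla\psi|\lesssim\psi^2+|N|^2$, the last fraction contributes at most $C\int(|N|^2/\varepsilon+|N||\nabla N|)\lesssim Y$. After integration by parts, the term $\nabla\mathcal L$ contributes at most $C\|\mathcal LN\|\sqrt{Y/\varepsilon}$. It remains to show that $\|\mathcal LN\|^2\lesssim\varepsilon Y$.

Let $P_j(\tau)=\int_0^\tau\min\{j,\ln^2(1+r^{-2})\}\,dr$. Then $|P_j(\tau)|+|\tau|P_j'(\tau)\le C$ uniformly in $j$ and $\tau$. Put $\tau=\psi/|N|$. The field $|N|P_j(\tau)N$, extended by zero at $N=0$, is a $C^1$ function of $(\psi,N)$. Its divergence is

$$P_j'(\tau)\,N\cdot\nabla\psi+O(|N||\nabla N|).$$

Integrate this, and use $\varepsilon N\cdot\nabla\psi\ge(1-C|\tau|)|N|^2$. We obtain

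$$\int P_j'(\tau)|N|^2\lesssim\|N\|^2+\varepsilon\|N\|\|\nabla N\|\lesssim\varepsilon Y .$$

Let $j\to\infty$ and use $\mathcal L\le\ln(1+\tau^{-2})$. ∎

### 3.3. A compressible test field

**Proposition 3.3.** *For $t_0<t_1$ in $\mathcal T$,*

$$
\Big|\iint\frac{af}\varepsilon\,\xi\cdot N\Big|\lesssim L\gamma^2+\int_{t_0}^{t_1}\big(E_{\rm int}+L\gamma\sqrt m\|\nabla q\|\big)dt+\varepsilon L\iint|\nabla u|(1+|\nabla\phi|).
$$

*Proof. Step 1: the test field.* Let $F$ be the smooth function on $I^\circ$ with $F^2=2W$ and $F=f$ between the wells. It has simple zeros at $\phi_\pm$. With $r_\pm=r-\phi_\pm$, write

$$\frac1{F(r)}=\sum_\pm\frac{c_\pm}{r_\pm}+R_0'(r),\qquad R_0\in C^\infty(I^\circ).$$

Set $R_\gamma=\frac12\sum_\pm c_\pm\ln(r_\pm^2+\gamma^2)+R_0-c_\gamma$, where $c_\gamma$ is determined by $\int_{\phi_-}^{\phi_+}\varrho'R_\gamma=0$. The logarithm is integrable, so $c_\gamma=O(1)$. Fix $\zeta\in C_c^\infty(I^\circ)$ equal to $1$ near $[\phi_-,\phi_+]$, and define

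$$k(r)=\zeta(r)\int_{\phi_-}^r\varrho'R_\gamma,\qquad R=\frac{k'}{\varrho'},\qquad g=\sum_\pm\frac{\gamma^2}{r_\pm^2+\gamma^2}.$$

Then $k(\phi_\pm)=0$, and

$$
|k'|\lesssim L,\qquad|k|\lesssim L\sqrt W,\qquad R'=\sum_\pm\frac{c_\pm r_\pm}{r_\pm^2+\gamma^2}+O(1).\tag{3.2}
$$

Moreover $|R'|\sqrt W\lesssim1$ on the support of $R$, and $|1-fR'|\lesssim g$ between the wells.

We apply (2.7) with $\beta=\varepsilon k$ and $A=a\xi$. Its right side is $O(\varepsilon L)$. The viscous term is bounded by the last term in the proposition. The spatial integral of the term with $q$ is bounded by

$$C\varepsilon\|k(\phi)\|\|\nabla q\|\lesssim L\varepsilon^{3/2}\|\nabla q\|\le L\gamma\sqrt m\|\nabla q\|.$$

*Step 2: the capillary term.* We have

$$-\varepsilon\int\frac\mu{\varrho'}\operatorname{div}(kA)=-\varepsilon\int RA\cdot\mu\nabla\phi-\varepsilon\int\frac{\mu k}{\varrho'}\operatorname{div}A .$$

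In the last integral, integrate $\Delta\phi$ by parts and use $|W'k|\lesssim LW$. By (2.4), this term is $O(\varepsilon L)$. In the other integral use (1.2). The result is

$$
-\varepsilon\int\frac\mu{\varrho'}\operatorname{div}(kA)=\int R'\Big(W-\frac{\varepsilon^2}2|\nabla\phi|^2\Big)A\cdot\nabla\phi+O(\varepsilon L).\tag{3.3}
$$

Now expand

$$W-\frac{\varepsilon^2}2|\nabla\phi|^2=\Big(W_o+\frac12(1-|\xi|^2)f^2\Big)-\frac12|N|^2-f\xi\cdot N.$$

The bracket contributes $O(E_{\rm int})$ to (3.3), by $|R'|\sqrt W\lesssim1$ and (2.3). The term $|N|^2$ contributes $O(Y)$. Indeed, Lemma 3.2 handles the singular part of $R'$ in (3.2), and Lemma 3.1 gives $\int|N|^2|\nabla\phi|\lesssim Y$ for the bounded part.

Since $\varepsilon A\cdot\nabla\phi=a(\xi\cdot N+f|\xi|^2)$, the last term contributes

$$-\int\frac{af}\varepsilon\xi\cdot N+O\Big(E_{\rm int}+\int\frac{g^2f^2}\varepsilon\Big).$$

To estimate the remainder, insert $f^2=(1-|\xi|^2)f^2+f\xi\cdot(\varepsilon\nabla\phi-N)$. Young's inequality and an integration by parts give

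$$\frac12\int\frac{g^2f^2}\varepsilon\le CE_{\rm int}+\int g^2f\,\xi\cdot\nabla\phi\le CE_{\rm int}+C\int_Ig^2f\,dr\lesssim E_{\rm int}+\gamma^2 .$$

Integrate in time and apply Lemma 3.1. ∎

## 4. A corrector for the viscosity jump

Let $X_0(t,\cdot):\Gamma_0=\Gamma(0)\to\Gamma(t)$ be the flow of $v$. On the tube $\{|s|<s_0\}$ we use the coordinates

$$x=X_0(t,y)+s\,n(t,X_0(t,y)),\qquad y\in\Gamma_0 .$$

A dot denotes the time derivative at fixed $(y,s)$. Thus $\dot g=\partial_tg+v_X\cdot\nabla g$, where $v_X$ is smooth and $|v-v_X|\lesssim|s|$. Integrals in $s$ are over $(-s_0,s_0)$. Functions of $y$ are extended constantly along normals, and by zero outside the tube.

**Proposition 4.1.** *There is $\ell_0>0$ with the following property. Let $\sqrt\varepsilon\le\ell\le\ell_0$, and suppose that $E\le\ell^2$ on $\mathcal T\cap[t_0,t_1]$. Then there are functions $h_\ell(t,y)$ and $M(t,y)\ge0$, and a solenoidal field $w\in L^\infty_tW^{1,\infty}_x\cap H^1_tL^2_x$ supported in the tube, such that $|h_\ell|\le s_0/2$ and*

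$$
|h_\ell|+|\nabla h_\ell|\lesssim M\lesssim1,\qquad\|M\|^2\lesssim E_{\rm int}+E_{\rm vol},\qquad\int M^2e\lesssim\ell^2.\tag{4.1}
$$

*With $\chi_h=1_{\{s>h_\ell\}}$ and $z=u-v-w$, we also have*

$$\|\theta-\chi_h\|^2\le\|\theta-\chi_h\|_{L^1}\lesssim\ell^2,\tag{4.2}$$

$$|w|+|\nabla(w\cdot\xi)|+\big|\nabla w-(\chi_h-\chi)(\nabla v^+-\nabla v^-)\big|\lesssim M,\tag{4.3}$$

$$\|\partial_tw+v\cdot\nabla w\|\lesssim\ell+\|z\|_{H^1}.\tag{4.4}$$

*Here (4.1)–(4.3) hold on $\mathcal T\cap[t_0,t_1]$, and (4.4) holds for almost every time.*

*Proof. Step 1: the height function.* Define

$$h=\int(\chi-\theta)\,ds,\qquad\mathcal I=\int e\,ds,\qquad\mathcal R=\int\tilde e\,ds,\qquad G=|h|+\sqrt{\mathcal R}+\mathcal R .$$

We have $\mathcal I=\mathcal R-\sigma\int\eta'\theta\,ds\lesssim1+\mathcal R$, and $\sigma|\nabla\theta|\le e$. The tangential part of $\sigma\nabla\theta$ is that of $fN/\varepsilon$. Hence (2.3) gives

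$$
|\nabla h|+\int|s||\nabla\theta|\,ds\lesssim\sqrt{\mathcal I\mathcal R}\lesssim G.\tag{4.5}
$$

Since $|\chi-\theta|\le1$, we have $\big(\int|\chi-\theta|\,ds\big)^2\le4\int|s||\chi-\theta|\,ds$. Therefore

$$
\|h\|_{L^2(\Gamma_0)}^2+\|\chi-\theta\|_{L^1}^2\lesssim E_{\rm vol},\qquad\|\mathcal R\|_{L^1(\Gamma_0)}\lesssim E_{\rm int}.\tag{4.6}
$$

On almost every normal segment, $\sigma(\partial_s\theta)_-\le\tilde e$. So the running maximum $\bar\theta(s)=\max_{s'\le s}\theta(s')$ satisfies $0\le\bar\theta-\theta\le\mathcal R/\sigma$. Let $h'$ be a point where $\bar\theta$ crosses $1/2$, or the appropriate endpoint if there is none. Then

$$|\theta-1_{\{s>h'\}}|\lesssim\theta(1-\theta)+\mathcal R,\qquad|h-h'|\le\int|\theta-1_{\{s>h'\}}|\,ds .$$

By (2.4) and (2.5),

$$\int_{\Gamma_0}\!\int|\theta-1_{\{s>h\}}|\,ds\,dy\lesssim\varepsilon+E_{\rm int}\lesssim\ell^2.\tag{4.7}$$

*Step 2: mollification.* For $0<\kappa\le1$, let $B_\kappa(y)\subset\Gamma_0$ be the geodesic ball of radius $r_0\kappa$, where $r_0$ is small and fixed. Define $J_\kappa$ by a fixed partition of unity and convolution in charts, at a scale equal to a small multiple of $\kappa$. Write $D=(\nabla_y,\partial_\kappa)$. The kernels $\Phi$ of $J_\kappa$ and $\kappa DJ_\kappa$ at $y$ satisfy

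$$\operatorname{supp}\Phi\subset B_\kappa(y),\qquad|\Phi|+\kappa|\nabla\Phi|\lesssim\kappa^{1-d}.\tag{4.8}$$

The usual convolution estimates and (4.5) give

$$
|J_\kappa h|+|DJ_\kappa h|+\kappa|D^2J_\kappa h|\lesssim\langle G\rangle_{B_\kappa(y)},\qquad\|J_\kappa h-h\|_{L^1}\lesssim\kappa\|G\|_{L^1}.\tag{4.9}
$$

Let $\mathcal Mg(y)=\sup_{\ell\le\kappa\le1}\langle|g|\rangle_{B_\kappa(y)}$, and set $h_\ell=J_\ell h$ and $M=\mathcal MG$. Because $\dim\Gamma_0\le2$, (4.6) implies

$$\langle G\rangle_{B_\kappa(y)}\lesssim\frac\ell\kappa+\frac{\ell^2}{\kappa^2}\lesssim\frac\ell\kappa\qquad(\ell\le\kappa\le1).\tag{4.10}$$

Thus $M\lesssim1$. The weak $(1,1)$ inequality and the bound $\mathcal M\mathcal R\lesssim1$ give $\|\mathcal M\mathcal R\|_{L^2}^2\lesssim E_{\rm int}$. The $L^2$ maximal inequality applies to $|h|+\sqrt{\mathcal R}$. Together with $\mathcal I\lesssim1+\mathcal R$, this proves (4.1).

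Integrating $\partial_\kappa J_\kappa h$ from $\ell$ to $1$ gives $|h_\ell|\lesssim\ell|\ln\ell|$, so $|h_\ell|\le s_0/2$ if $\ell_0$ is small. Inside the tube, (4.2) follows from (4.7) and (4.9). Outside it, $\int|\theta-\chi|\lesssim E_{\rm vol}$.

*Step 3: the corrector.* We let the mollification scale grow with the distance from the graph of $h_\ell$, as in the construction of a regularized distance [19]. In the tube set

$$
\kappa=\ell+(s-h_\ell)_+,\qquad\hat h=(J_\kappa h)(y),\qquad\hat s=(s-h_\ell)_++h_\ell-\hat h,\qquad\omega=\tfrac12(\hat s^2-s_+^2).
$$

Then $\hat s=0$ on and below the graph, and $\hat s=s-\hat h$ above it. By (4.9) and (4.10),

$$
|\nabla\kappa|\lesssim1,\qquad|\nabla^2h_\ell|\lesssim M/\ell,\qquad\kappa|\partial_\kappa J_\kappa h|\lesssim\ell,\qquad|\hat s|\lesssim\kappa,\qquad|\hat s-s_+|\lesssim M.\tag{4.11}
$$

The chain rule now gives $|\nabla\hat h|+\kappa|\nabla^2\hat h|\lesssim M$ above the graph. Since $\hat s$ vanishes on the graph, $\omega\in W^{2,\infty}$, and

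$$|\omega|+|\nabla\omega|+\big|\nabla^2\omega-(\chi_h-\chi)\,n\otimes n\big|\lesssim M.$$

Extend the field $\mathbf j$ from (2.1) constantly along normals, and define

$$\mathbb A=\eta(s)(\mathbf j\otimes n-n\otimes\mathbf j),\qquad w_i=\sum_k\partial_k(\omega\mathbb A_{ik}).$$

As $\mathbb A$ is antisymmetric, $\operatorname{div}w=0$. Moreover $w=O(M)$ and

$$\nabla w=(\chi_h-\chi)\,\eta(s)\,\mathbf j\otimes n+O(M).$$

This proves (4.3), because $\mathbf j\cdot\xi=0$, and $|s|\lesssim M$ wherever $\chi_h\ne\chi$.

*Step 4: the time derivative.* Put $Z=\int(|z|+|\nabla z|)\,ds$. Then

$$\sup_s|z|\lesssim Z,\qquad\|Z\|_{L^2(\Gamma_0)}\lesssim\|z\|_{H^1}.\tag{4.12}$$

By (1.4), $h\in W^{1,1}(0,T;L^1(\Gamma_0))$ and

$$\dot h=\int\Big((u-v_X)\cdot\nabla\theta+\frac{fb}\sigma\operatorname{div}z\Big)ds=\int z\cdot\nabla\theta\,ds+O(Z+M+G).$$

Here we used $|w+v-v_X|\lesssim M+|s|$ and (4.5).

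Let $\Phi$ satisfy (4.8) with $\kappa\ge\ell$, and let $B=B_\kappa(y)$. In local coordinates write $z\cdot\nabla\theta=\tilde z\cdot\nabla_{y,s}\theta$, and let $\bar z(s)=\langle\tilde z(\cdot,s)\rangle_B$. Since $\langle\mathcal I\rangle_B\lesssim1$,

$$\Big|\int_B\!\int\Phi\,\bar z\cdot\nabla_{y,s}\theta\Big|\lesssim\sup_s|\bar z|\lesssim\langle Z\rangle_B .$$

In the integral containing $\tilde z-\bar z$, move the derivative off $\theta$. We use $|\theta|\le1$, the $L^1$ Poincaré inequality on $B$ for the term with $\nabla\Phi$, and (4.12) for the boundary terms at $s=\pm s_0$. This integral is also $O(\langle Z\rangle_B)$. Consequently, with $M'=\mathcal M(Z+M+G)$,

$$|J_\kappa\dot h|+\kappa|DJ_\kappa\dot h|\lesssim M'\quad(\ell\le\kappa\le1),\qquad\|M'\|\lesssim\ell+\|z\|_{H^1}.$$

Above the graph,

$$\dot\omega=-\hat s\,\big(J_\kappa\dot h-(\partial_\kappa J_\kappa h)\,J_\ell\dot h\big),$$

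and $\dot\omega=0$ on and below it. By (4.9) and (4.11), $|\dot\omega|+|\nabla\dot\omega|\lesssim M'$. In coordinates, $w$ is a linear combination of $\omega$ and its first derivatives with smooth coefficients. Hence $|\dot w|\lesssim M+M'$. Finally $|(v-v_X)\cdot\nabla w|\lesssim M$ by (4.3). This proves (4.4). ∎

## 5. Proof of Theorem 1.3

Let $t_0<t_1$ belong to $\mathcal T$, let $L\gamma\le\ell\le\ell_0$, and suppose that

$$\mathcal H:=E+\mathcal D\le\ell^2\quad\text{on }\mathcal T\cap[t_0,t_1].\tag{5.1}$$

Take $w$ from Proposition 4.1, and put $V=v+w$ and $z=u-V$. Then $|\nabla V|\lesssim1$, $\|z\|\lesssim\ell$ and $\operatorname{div}z=\operatorname{div}u$. Since $\|w\|^2\lesssim E_{\rm int}+E_{\rm vol}$, the quantity

$$\mathcal H_w=\int\frac\rho2|z|^2+E_{\rm int}+E_{\rm vol}+\mathcal D$$

is comparable to $\mathcal H$. We call a function of time *admissible* if it is $O(\ell^2+\ell\|\nabla z\|)$. By (4.1) and (4.12), the quantities

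$$\int_{\Gamma_0}M(Z+M)\,dy\quad\text{and}\quad\int|\chi_h-\chi|(|z|+|w|)\tag{5.2}$$

are admissible.

### 5.1. The relative energy identity

By mollification, $V$ may be used in case (a) of (1.5). The continuity equation and (1.4) give

$$\frac d{dt}\int\frac\rho2|V|^2=\int\rho V\cdot(\partial_tV+u\cdot\nabla V),$$

$$\frac d{dt}\,\sigma\!\int H\theta=-\int\big(\sigma\partial_t\xi\cdot\nabla\theta+\sigma Hu\cdot\nabla\theta+Hfb\operatorname{div}z\big).$$

Combining these identities with the definition of $\mathcal D$, we obtain

$$
\big[\mathcal H_w-E_{\rm vol}\big]_{t_0}^{t_1}+\iint\big(S(\nabla z):\nabla z+m|\nabla q|^2\big)=\int_{t_0}^{t_1}(\Xi_1+\Xi_2)\,dt,\tag{5.3}
$$

where

$$\Xi_1=-\int\big(\varepsilon\nabla\phi\otimes\nabla\phi:\nabla V+\sigma(\partial_t\xi+HV)\cdot\nabla\theta\big),$$

$$\Xi_2=-\int\big(\rho z\cdot(\partial_tV+u\cdot\nabla V)+2\nu\,\mathbb DV:\nabla z+\sigma Hz\cdot\nabla\theta+Hfb\operatorname{div}z\big).$$

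### 5.2. The capillary terms

The field $HV+(\nabla V)\xi-(V\cdot\nabla)\xi=\operatorname{div}(V\otimes\xi-\xi\otimes V)$ is solenoidal, hence orthogonal to $\nabla\theta$. Use this, the symmetry of $\nabla\xi$, and the relations $\sigma\nabla\theta=f\nabla\phi$ and $\varepsilon\nabla\phi=N+f\xi$. We get

$$
\Xi_1=-\frac1\varepsilon\int\Big(N\cdot(\nabla V)N+fN\cdot\big(\partial_t\xi+\nabla(V\cdot\xi)\big)+\frac{f^2}2(\partial_t+V\cdot\nabla)|\xi|^2\Big).
$$

By (2.2), (2.3) and (4.3),

$$\Xi_1=-\int\frac{af}\varepsilon\xi\cdot N+O\Big(\int(\tilde e+M^2e)\Big).$$

The error is $O(\ell^2)$. Since $|\nabla u|\lesssim|\nabla z|+1$, (2.4) and (2.6) give

$$\varepsilon L\int|\nabla u|(1+|\nabla\phi|)\lesssim L\sqrt\varepsilon\,(\|\nabla z\|+\ell),$$

which is admissible. Proposition 3.3 therefore yields

$$
\Big|\int_{t_0}^{t_1}\Xi_1\Big|\lesssim\gamma\ell+\int_{t_0}^{t_1}\ell\big(\ell+\|\nabla z\|+\sqrt m\|\nabla q\|\big).\tag{5.4}
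$$

### 5.3. The inertial, viscous and pressure terms

The last term of $\Xi_2$ is admissible by (2.4). In the first, write

$$\partial_tV+u\cdot\nabla V=(\partial_tv+v\cdot\nabla v)+(\partial_tw+v\cdot\nabla w)+(z+w)\cdot\nabla V.$$

The last two summands give admissible terms, by (4.3) and (4.4).

For a pair $g^\pm$, write $g_h=\chi_hg^++(1-\chi_h)g^-$. By (2.5) and (4.2),

$$\|\rho-\rho_h\|+\|\nu-\nu_h\|+\|\theta-\chi_h\|\lesssim\ell .$$

By (4.3), $2\nu_h\mathbb DV=\Sigma_h+p_h\mathbb I+O(M)$. Thus, up to admissible terms, $\Xi_2$ equals

$$\int\Big(-\rho_hz\cdot(\partial_tv+v\cdot\nabla v)-\Sigma_h:\nabla z+\sigma\chi_h\operatorname{div}(Hz)-p_h\operatorname{div}u\Big).$$

Let $\Gamma_h$ be the graph of $h_\ell$. Its unit normal is $n_h=n+O(M)$. Integration by parts turns the last expression into

$$
\int z\cdot\big((\operatorname{div}\Sigma)_h-\rho_h(\partial_tv+v\cdot\nabla v)\big)+\int_{\Gamma_h}z\cdot(\Sigma^+-\Sigma^--\sigma H\mathbb I)n_h-\int p_h\operatorname{div}u .
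$$

By (1.3), the first integrand vanishes where $\chi_h=\chi$, and it is $O(|z|)$ elsewhere. The stress condition in (1.3) shows that the second integrand is $O(M|z|)$. Both integrals are admissible by (5.2).

It remains to treat the pressure. Choose smooth functions $g_\pm$ on $I$ that vanish at both wells and satisfy $-bg_\pm'=1$ at $\phi_\pm$ and $g_\pm'=0$ at $\phi_\mp$. By (1.4),

$$\frac d{dt}\int p^\pm g_\pm=\int g_\pm(\partial_t+u\cdot\nabla)p^\pm+\int p^\pm(g_\pm-bg_\pm')\operatorname{div}u .$$

From (2.4)–(2.6) and (4.2) we have

$$\Big\|\sum_\pm p^\pm(g_\pm-bg_\pm')-p_h\Big\|\lesssim\ell,\qquad\|g_\pm\|_{L^1}\lesssim\gamma\ell,\qquad\|g_\pm\|\lesssim\ell .$$

Since $|u|\lesssim1+|z|$, the first integral on the right is admissible. The endpoint values are $O(\gamma\ell)$. Therefore

$$
\Big|\int_{t_0}^{t_1}\Xi_2\Big|\lesssim\gamma\ell+\int_{t_0}^{t_1}\ell(\ell+\|\nabla z\|).\tag{5.5}
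$$

### 5.4. The volume error

Write $\vartheta=\vartheta(s)$. The function $\chi$ is transported by $v$. Also $\int\chi\operatorname{div}(\vartheta(z+w))=0$, because $\vartheta$ vanishes on $\Gamma$. Hence

$$
\frac d{dt}E_{\rm vol}=\int(\chi-\theta)\big((\partial_t+v\cdot\nabla)\vartheta+(z+w)\cdot\nabla\vartheta+\vartheta\operatorname{div}z\big)+\frac1\sigma\int\vartheta fb\operatorname{div}z .
$$

This is admissible by (2.2), (2.4), (4.2), (5.2) and the bound $\|(\chi-\theta)\vartheta\|^2\lesssim E_{\rm vol}$.

### 5.5. Conclusion

Insert these bounds into (5.3) and use Young's inequality. Under (5.1) we obtain

$$
\mathcal H(t_1)+\int_{t_0}^{t_1}\big(\|\nabla z\|^2+m\|\nabla q\|^2\big)\le C_0\big(\mathcal H(t_0)+\gamma\ell+(t_1-t_0)\ell^2\big),\tag{5.6}
$$

with $C_0\ge1$ independent of $\varepsilon$, $m$ and $\ell$.

On $\mathcal T$ we have

$$\mathcal H(t)=\mathcal E(0)-\int_0^t\!\!\int\big(S:\nabla u+m|\nabla q|^2\big)+\int\Big(\frac\rho2|v|^2-\rho u\cdot v+\sigma H\theta\Big)+E_{\rm vol}.$$

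By (1.5) with $\varphi=v$, this is the restriction of a continuous function on $[0,T]$.

Let $\gamma$ be so small that $L\ge8C_0$, and choose

$$\ell^2=8C_0\mathcal H(t_0)+L^2\gamma^2 .$$

If $t_1-t_0\le1/(8C_0)$, the right side of (5.6) is at most $3\ell^2/8$. By continuity, (5.1) and (5.6) then hold on the whole of such an interval, provided that $\ell\le\ell_0$.

Start from $\mathcal H(0)=E(0)$ and repeat this argument. The number of steps needed to cover $[0,T]$ depends only on $C_0T$, so $\ell\lesssim\Lambda$ at every step. In particular $\ell\le\ell_0$ throughout if $c$ is small. This proves (1.8).

Finally, $\|\nabla w\|^2\lesssim\ell$ by (4.1) and (4.3). Together with (5.6), (4.6) and (2.5), this gives (1.9). ∎

## 6. Proof of Theorem 1.4

Sufficiency follows from Theorem 1.3. Conversely, assume that $E(t)\to0$ for almost every $t$. Choose such a time $t_1$, belonging to all the sets $\mathcal T$, with $|\Gamma(t_1)|\ne|\Gamma(0)|$. The estimates (2.3)–(2.5) and (4.6) do not require $\gamma$ to be small.

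At $t=0$ and $t=t_1$ we have $\theta\to\chi$ in $L^1$, and therefore

$$\frac1\varepsilon\int f^2=\frac1\varepsilon\int\big((1-|\xi|^2)f^2-f\xi\cdot N\big)-\sigma\int H\theta\longrightarrow\sigma|\Gamma(t)|.$$

The function $g=f^2-2bff'$ is Lipschitz and satisfies $|g|\lesssim f$. By (1.4), $\frac d{dt}\int f^2=\int g\operatorname{div}u$. Thus, for small $\varepsilon$,

$$c\,\varepsilon\le\Big|\int_0^{t_1}\!\!\int g(\phi)\operatorname{div}u\Big| .$$

We have $\|g(\phi)\|\lesssim\varepsilon^{1/2}$ and $\|\nabla g(\phi)\|\lesssim\varepsilon^{-1/2}$. Apply the Cauchy–Schwarz inequality, once directly and once after substituting $\operatorname{div}u=m\Delta q$ and integrating by parts. This gives

$$
\int_0^{t_1}\|\operatorname{div}u\|^2\gtrsim\varepsilon,\qquad\int_0^{t_1}m\|\nabla q\|^2\gtrsim\frac{\varepsilon^3}m.\tag{6.1}
$$

The second bound is trivial if $m=\infty$. This proves the lower bound in the theorem.

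At $t=0$ and $t=t_1$, the energy $\mathcal E(t)$ converges to $\sum_\pm\int_{\Omega^\pm}\frac12\rho^\pm|v|^2+\sigma|\Gamma(t)|$. By the energy identity for (1.3), this quantity decreases between the two times by $\sum_\pm\int_0^{t_1}\int_{\Omega^\pm}2\nu^\pm|\mathbb Dv|^2$.

Moreover, $u\rightharpoonup v$ in $L^2_tH^1_x$, and $\phi\to\phi_\pm$ in measure on $\Omega^\pm$. By lower semicontinuity, the lower limit of $\int_0^{t_1}\int S:\nabla u$ is at least that decrease. So (1.6) forces $\int_0^{t_1}m\|\nabla q\|^2\to0$. By (6.1), $\varepsilon^3/m\to0$. ∎

## Appendix A. Existence of weak solutions

**Proposition A.1.** *Let Assumption 1.1 hold, $0<\varepsilon\le1$ and $0<m\le\infty$. Let $(u_0,\phi_0)$ have finite energy, with $\phi_0$ valued in $I$ and not identically an endpoint. Then a weak solution exists on every interval $[0,T]$.*

*Proof.* Here $C$ may depend on $\varepsilon,m,T$ and the data, while $C_*$ depends only on $I,\varrho,\nu,\lambda$.

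*Step 1: regularization.* Extend $W$ by $+\infty$ outside $I$, and let $\partial W$ be the subdifferential of this semiconvex function. For $\delta>0$ consider

$$
\begin{aligned}
&\partial_t\phi+u\cdot\nabla\phi+b\operatorname{div}u=-\delta\mu,\qquad\mu=-\varepsilon\Delta\phi+\psi/\varepsilon,\qquad\psi\in\partial W(\phi),\\
&\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\tfrac\delta2\varrho'\mu u+\delta|u|^2u+\nabla(b\mu)-\mu\nabla\phi+\nabla q=\operatorname{div}S,
\end{aligned}\tag{A.1}
$$

with $q=m^{-1}\Delta^{-1}\operatorname{div}u$. Testing with $\mu$ and $u$ gives the energy law with the additional dissipation $\delta\int(\mu^2+|u|^4)$.

Use a Fourier–Galerkin approximation for $u$. Given $u$, the first line is a parabolic variational inequality with Lipschitz lower-order terms. By the standard theory [11], it has a unique $I$-valued solution with $\partial_t\phi,\Delta\phi,\psi\in L^2(Q_T)$. Since $\rho$ is bounded below, Schauder's theorem solves the projected momentum equation locally in time. The energy law makes the solution global.

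We have

$$-\int\psi\Delta\phi\ge-C\|\nabla\phi\|^2,\qquad\|\nabla\phi\|_{L^4}^2\le C_*\|\Delta\phi\|,$$

the latter because $\phi$ is bounded. So, for fixed $\delta$, the functions $\mu,\psi,\Delta\phi,\partial_t\phi$ are bounded in $L^2(Q_T)$, and $u,\nabla\phi$ are bounded in $L^4(Q_T)$. In particular $\phi$ is compact in $C_tL^2_x\cap L^2_tH^1_x$.

Each Fourier mode of $\rho u$ is bounded in $W^{1,1}(0,T)$, so $\rho u$ is compact in $L^2_tH^{-1}_x$. Hence $\int_{Q_T}\rho|u|^2$ converges along a subsequence, and $u$ converges strongly in $L^2(Q_T)$. The limit solves (A.1) and satisfies the energy inequality.

*Step 2: the BD identity.* Test the momentum equation with $\varphi=\nabla\phi/\rho=\nabla k(\phi)$, where $k'=1/\varrho$. This is justified because

$$\varphi\in L^2_tH^1_x\cap L^4(Q_T),\quad\partial_t\varphi\in L^2_tH^{-1}_x,\quad\rho u\in L^2_tH^1_x,\quad\partial_t(\rho u)\in L^2_tH^{-1}_x+L^{4/3}(Q_T).$$

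Writing $D_t=\partial_t+u\cdot\nabla$, we have

$$\int\rho u\cdot D_t\varphi=-\int\operatorname{div}(\rho u)\,D_tk(\phi)-\int(u\cdot\nabla u)\cdot\nabla\phi.$$

Insert (A.1), and use $\operatorname{div}(u\operatorname{div}u-u\cdot\nabla u)=(\operatorname{div}u)^2-\nabla u:\nabla u^{\mathsf T}$.

For the potential term, note that $\Delta\phi=0$ almost everywhere on $\{\phi\in\partial I\}$. Truncating $\phi$ to compact subintervals of $I^\circ$ then gives $-\int(\psi/\varrho')\Delta\phi=\int(W'/\varrho')'|\nabla\phi|^2$. Altogether,

$$
\mathcal B_\delta=-\Big[\int u\cdot\nabla\phi\Big]_{t_0}^{t_1}+\iint\Big((b-\phi)(\operatorname{div}u)^2+\phi\,\nabla u:\nabla u^{\mathsf T}\Big)+r_\delta,\tag{A.2}
$$

where

$$|r_\delta|\le C\delta\iint\big(|\mu||\nabla u|+|\mu||u||\nabla\phi|+|u|^3|\nabla\phi|\big)\le C\delta^{1/4}\big(1+\|\nabla\phi\|_{L^4(Q_T)}\big).$$

The other terms on the right of (A.2) are at most $C_*\mathcal E(0)/\sqrt\varepsilon$. Since $\|\nabla\varphi\|\le C_*\|\Delta\phi\|$, Young's inequality bounds $\phi$ in $L^2_tH^2_x$ uniformly in $\delta$.

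*Step 3: compactness.* As in [14], test with $\nabla\Delta^{-1}(\rho-\bar\rho)$, where $\bar\rho$ is the spatial mean of $\rho$. This field is bounded in $L^\infty_tW^{1,p}_x$ for all $p<\infty$, and in $H^1_tL^2_x$. Using (1.2) and Step 2, we obtain

$$\int_{Q_T}b\,\psi\,(\rho-\bar\rho)\le C.$$

Since $|\bar\rho(t)-\bar\rho(0)|\le C\sqrt\delta$, the mean stays in a compact subset of $\varrho(I^\circ)$ for small $\delta$. Semiconvexity gives $b\psi(\rho-\bar\rho)\ge c|\psi|-C$. Thus $\mu$ is bounded in $L^1(Q_T)$, and $\partial_t(\rho u)$ is bounded in $L^1_tH^{-3}_x$. Also $\partial_t\phi$ is bounded in $L^2_tL^{3/2}_x$.

As in Step 1, along a subsequence, $u_\delta\to u$ in $L^2(Q_T)$ and $\phi_\delta\to\phi$ in $C_tL^2_x\cap L^2_tH^1_x$. The fields $\nabla u_\delta$ and $\Delta\phi_\delta$ converge weakly in $L^2(Q_T)$. This suffices for (1.4), for (1.6), and for both cases of (1.5). In case (b), $\psi=W'(\phi)$ is bounded where $\phi\in\operatorname{supp}\beta$, and no term has more than one weakly convergent factor.

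*Step 4: the BD inequality.* Let $X_\delta=\|\Delta(\phi_\delta-\phi)\|_{L^2((t_0,t_1)\times\mathbb T^d)}$. Up to terms tending to zero in $L^2$,

$$\nabla\varphi_\delta-\nabla\varphi=k'(\phi_\delta)\nabla^2(\phi_\delta-\phi)+k''(\phi_\delta)\,\nabla(\phi_\delta-\phi)\otimes\nabla(\phi_\delta-\phi).$$

The right side has $L^2$ norm at most $C_*X_\delta$. Expand $|\Delta\phi_\delta|^2$ around $\Delta\phi$, and apply Fatou's lemma to the potential term. We obtain

$$\mathcal B_\delta\ge\mathcal B+C_*^{-1}\varepsilon X_\delta^2-C_*\sqrt{\mathcal E(0)}\,X_\delta-o(1)\ge\mathcal B-C_*\frac{\mathcal E(0)}\varepsilon-o(1).$$

Together with (A.2), this proves (1.7) with $K=K(I,\varrho,\nu,\lambda)$. ∎
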